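\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathfrak{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\def\L{\Lambda}
\def\l{\lambda}

\begin{document}

\title{Exponential bases and the size of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If a compact set, or an open set of finite measure, in $\R^d$ admits a Riesz basis of exponentials, then its boundary has measure zero. In particular, no Cantor set of positive measure admits such a basis. We deduce this from boundary corrections to Landau's density inequalities, which hold for every set of finite measure.
\end{abstract}

\section{Introduction}

Nitzan, Olevskii and Ulanovskii [NOU] proved that $L^2(S)$ has an exponential frame whenever the set $S$ has finite measure. This note is about the next question: for which sets can such a frame be free of redundancy? We show that the boundary of $S$ forces redundancy, and we estimate how much.

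Throughout, $S\subset\R^d$ is measurable and $0<|S|<\infty$, where $|S|$ is the Lebesgue measure. For a nonempty set $\L\subset\R^d$ put
$$
E(\L):=\{e_\l\}_{\l\in\L},\qquad e_\l(t):=e^{2\pi i\l\cdot t}.
$$
This system is a \emph{frame} in $L^2(S)$ with bounds $0<A\le B$ if
$$
A\|f\|^2\le\sum_{\l\in\L}|\langle f,e_\l\rangle|^2\le B\|f\|^2\qquad\forall f\in L^2(S).
$$
It is a \emph{Riesz sequence} with these bounds if
$$
A\sum_{\l\in\L}|c_\l|^2\le\Big\|\sum_{\l\in\L}c_\l e_\l\Big\|^2_{L^2(S)}\le B\sum_{\l\in\L}|c_\l|^2\qquad\forall c\in \ell^2(\L).
$$
A complete Riesz sequence is called a \emph{Riesz basis}; it is a frame with the same bounds. We always write $K:=B/A$.

Let $D^+(\L)$ and $D^-(\L)$ be the upper and lower uniform densities of $\L$, that is, the upper and lower limits of $\#(\L\cap Q)/|Q|$ over cubes $Q$ with $|Q|\to\infty$. Landau's inequalities ([L]; see [NO] for unbounded sets) state that $D^+(\L)\le|S|$ for Riesz sequences and $D^-(\L)\ge|S|$ for frames. One can come arbitrarily close to the critical value $|S|$, see [BV1], [BV2].

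Riesz bases of exponentials are known to exist for finite unions of intervals [KN], for bounded Riemann measurable multi-tiles [GL], and for convex polytopes all of whose faces are centrally symmetric [DL]. The first set without such a basis was constructed by Kozma, Nitzan and Olevskii [KNO]. It is a specially designed infinite union of intervals; for further examples of this type see Lee [Le]. Recently Ortega-Cerd\`a [OC] and Wan [W] excluded the disk, the triangle and some other domains. Here we obtain an obstruction which requires no regularity and no special structure of the boundary $\partial S$.

\medskip\noindent{\bf Theorem 1} {\sl Let $S\subset\R^d$ be a compact set of positive measure, or a nonempty open set of finite measure. If $L^2(S)$ has a Riesz basis of exponentials, then $|\partial S|=0$.}

\medskip
Thus there is no Riesz basis of exponentials on any compact nowhere dense set of positive measure, on any dense open set of finite measure, or on any planar domain bounded by a Jordan curve of positive area. More precisely, the measure of the boundary enters Landau's inequalities.

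\medskip\noindent{\bf Theorem 2} {\sl (i) If $S$ is compact and $E(\L)$ is a Riesz sequence in $L^2(S)$, then
$$
D^+(\L)\le|S|-\frac{|\partial S|}{K}.
$$
(ii) If $S$ is open and $E(\L)$ is a frame in $L^2(S)$, then
$$
D^-(\L)\ge|S|+\frac1K\,\sup_{u\in\R^d}|\partial S\cap(S+u)|.
$$}

Both statements are limiting cases of a result on arbitrary measurable sets. Given a finite or countable set $H\subset\R^d$ with $0\in H$, define the inner and the outer $H$-boundary of $S$ by
$$
\partial^-_HS:=S\setminus\bigcap_{h\in H}(S+h),\qquad
\partial^+_HS:=\Big(\bigcup_{h\in H}(S+h)\Big)\setminus S .
$$

\medskip\noindent{\bf Theorem 3} {\sl Let $S\subset\R^d$ be any set of finite positive measure, and let $H$ be as above.

(i) If $E(\L)$ is a Riesz sequence in $L^2(S)$, then $D^+(\L)\le|S|$ and
$$
\sqrt{|\partial^-_HS|/K}\ \le\ \sqrt{|S|-D^+(\L)}+\sqrt{K\,|\partial^+_HS|}.
$$

(ii) If $E(\L)$ is a frame in $L^2(S)$, then $D^-(\L)\ge|S|$ and, for every $u\in\R^d$,
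$$
\sqrt{|\partial^+_HS\cap(S+u)|/K}\ \le\ \sqrt{D^-(\L)-|S|}+\sqrt{K\,|\partial^-_HS|}.
$$

(iii) If $E(\L)$ is a Riesz basis in $L^2(S)$, then for every $u\in\R^d$,
$$
|\partial^-_HS|\le K^2\,|\partial^+_HS|,\qquad |\partial^+_HS\cap(S+u)|\le K^2\,|\partial^-_HS|.
$$}

Part (iii) is a purely geometric necessary condition: each of the two boundaries controls the other, uniformly in $H$.

\medskip\noindent{\bf Remark 1}. The assumptions of Theorem 1 cannot be dropped. If $C\subset[0,1]$ is a Cantor set of positive measure, then $E(\Z)$ is an orthonormal basis on the bounded set $C\cup(([0,1]\setminus C)+2)$, whose boundary has positive measure. If $C_j\subset[0,1]$ are disjoint Cantor sets with $\sum|C_j|=1$, then $E(\Z)$ is an orthonormal basis on the closed nowhere dense set $\bigcup_j(C_j+2j)$.

The conclusion cannot be improved either. Let $C\subset(0,1)$ be any Cantor set of measure zero. Split the components of $(0,1)\setminus C$ into two families, each accumulating at every point of $C$, and let $V_1,V_2$ be their unions. Then $E(\Z)$ is an orthonormal basis on the compact set $\overline{V_1}\cup(\overline{V_2}+2)$, whose boundary contains $C$.

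\medskip\noindent{\bf Remark 2}. By Theorem 2, a Riesz sequence of upper density at least $(1-\epsilon)|S|$ on a compact nowhere dense set has $K\ge1/\epsilon$. The same holds for a frame of lower density at most $(1+\epsilon)|S|$ on a dense open set, since there the supremum in (ii) equals $|S|$. At the end of the note we check that (ii) can be an equality, and that (i) is sharp up to an absolute constant. The latter follows from the theorem of [NOU].

\medskip\noindent{\bf Remark 3}. Kolountzakis, Lev and Matolcsi [KLM] studied orthogonal exponential bases on Cantor sets of positive measure, and asked whether a bounded nowhere dense set can have such a basis. For closed sets, Theorem 1 gives a negative answer in every dimension, even for Riesz bases.

\medskip\noindent{\bf Remark 4}. Theorem 3 also detects boundaries of measure zero. Take $S=\bigcup_{n\ge2}[1/n,1/n+n^{-3}]$, and let $H$ be the set of rationals in $(-\eta,\eta)$. Then $|\partial^-_HS|\le\sum_n\min(n^{-3},2\eta)=O(\eta^{2/3})$. On the other hand, $\partial^+_HS$ fills the interval $(0,\sqrt\eta/2)\subset S-1/2$ up to a set of measure $O(\eta)$. Letting $\eta\to0$ in (iii), we see that $S$ has no Riesz basis of exponentials.

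\medskip\noindent{\bf Remark 5}. The conditions above are only necessary, and this note falls short of a characterization of the sets that admit a Riesz basis of exponentials. It also leaves open the case of bounded nowhere dense sets which are not closed.

\medskip
The proofs rest on two known ideas. The first is that the bounds of $E(\L)$ do not change when $S$ is translated; this was used as an obstruction to Riesz bases in [KNO]. The second is Landau's method of counting dimensions by traces. We apply the count to many translates of $S$ at once, assigning a suitable translate to each piece of the boundary.

\section{Traces}

In this section $U\subset\R^d$ is a set of finite positive measure, and $E(\L)$ satisfies the upper frame inequality in $L^2(U)$ with some constant $B_U$. We normalize the Fourier transform by $\hat f(\xi)=\int f\,\overline{e_\xi}$.

Applying the upper inequality to $e_\xi$, we get
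$$
\sum_{\l\in\L}|\widehat{1_U}(\l-\xi)|^2\le B_U|U|\qquad\forall\xi\in\R^d.
$$
The function $\widehat{1_U}$ is continuous and does not vanish at the origin. Hence the number of points of $\L$ in a unit cube is bounded uniformly (cf.\ [NOU], Lemma 6).

Let $D$ be either $D^+(\L)$ or $D^-(\L)$. Fix cubes $Q_k$ with $1\le|Q_k|\to\infty$ and
$$
\#(\L\cap Q_k)/|Q_k|\to D.
$$

\medskip\noindent{\bf Lemma 1} {\sl Let $w\in L^1(\R^d)$, $w\ge0$, and let $\mu$ be either the Lebesgue measure or the counting measure of $\L$. Then
$$
\int_{Q_k}\int_{Q_k^c}w(x-\xi)\,d\xi\,d\mu(x)+\int_{Q_k^c}\int_{Q_k}w(x-\xi)\,d\xi\,d\mu(x)=o(|Q_k|).
$$}

\noindent{\bf Proof}. After the substitution $y=x-\xi$, the left side becomes
$$
\int_{\R^d}w(y)\,\mu\big(Q_k\,\triangle\,(Q_k+y)\big)\,dy .
$$
The measure $\mu$ is uniformly bounded on unit cubes. So the ratio $\mu(Q_k\triangle(Q_k+y))/|Q_k|$ is bounded uniformly in $k$ and $y$, and tends to zero for each fixed $y$. It remains to use dominated convergence.

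\medskip
Consider the Hilbert space $L^2(\R^d)\oplus\ell^2(\L)$ and the following operators on it:
\begin{itemize}
\item $q$ is the orthogonal projection onto $\ell^2(\L)$;
\item $p_V$ is the orthogonal projection onto $L^2(V)$, for measurable $V\subset U$;
\item $T$ vanishes on $\ell^2(\L)$ and maps $f\in L^2(\R^d)$ to the sequence $\{\int_Uf\,\overline{e_\l}\}_{\l\in\L}$.
\end{itemize}
The operator $T$ is bounded, and $T^*c=1_U\sum c_\l e_\l$ for $c\in\ell^2(\L)$. Let $\A$ be the $C^*$-algebra generated by all these operators. Its unit is $p_U+q$.

The next lemma puts Landau's count in a convenient form. The construction of a trace from almost commuting projections is standard, see [Be].

\medskip\noindent{\bf Lemma 2} {\sl There is a positive linear functional $\tau$ on $\A$ such that $\tau(XY)=\tau(YX)$ for all $X,Y\in\A$, and
\begin{equation}\label{values}
\tau(q)=D,\qquad\tau(p_V)=|V|,\qquad\tau(Tp_VT^*)=D|V|\qquad\forall\, V\subset U.
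\end{equation}}

\noindent{\bf Proof}. Let $\Phi_k$ be the orthogonal projection onto the pairs $(f,c)$ such that both $\hat f$ and $c$ are supported in $Q_k$, and let $\Phi_k^\perp$ be the complementary projection. Denoting the Hilbert--Schmidt norm by $\|\cdot\|_2$, we have
\begin{equation}\label{hs}
\|(p_U+q)\Phi_k\|_2^2=|U||Q_k|+\#(\L\cap Q_k)=O(|Q_k|).
\end{equation}
Therefore, for $X\in\A$ the operator $\Phi_kX\Phi_k$ is of trace class, and its trace is $O(\|X\|\,|Q_k|)$. Set
$$
\tau(X):=\lim_k\frac{\tr(\Phi_kX\Phi_k)}{|Q_k|},
$$
the limit being taken along a fixed free ultrafilter. This functional is linear and positive. Equalities (\ref{values}) hold because $\tr(\Phi_kp_V\Phi_k)=|V||Q_k|$, and because every diagonal entry of the matrix $Tp_VT^*$ is equal to $|V|$.

We claim that
\begin{equation}\label{comm}
\|\Phi_kX-X\Phi_k\|_2^2=\|\Phi_kX\Phi_k^\perp\|_2^2+\|\Phi_k^\perp X\Phi_k\|_2^2=o(|Q_k|)\qquad\forall X\in\A.
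\end{equation}
The operators in $\A$ with this property form a $*$-algebra, and by (\ref{hs}) it is norm closed. So it is enough to check the generators. The projection $q$ commutes with $\Phi_k$. In the Fourier variables, $p_V$ is the integral operator with kernel $\widehat{1_V}(x-\xi)$, and $T$ has kernel $\widehat{1_U}(\l-\xi)$. For these operators (\ref{comm}) is Lemma 1 with $w=|\widehat{1_V}|^2$ and $w=|\widehat{1_U}|^2$, respectively.

Finally, for $X,Y\in\A$,
$$
\tr(\Phi_kXY\Phi_k)=\tr\big(\Phi_kX\Phi_k\cdot\Phi_kY\Phi_k\big)+\tr\big(\Phi_kX\Phi_k^\perp\cdot\Phi_k^\perp Y\Phi_k\big).
$$
The first term is symmetric in $X$ and $Y$. The second one is $o(|Q_k|)$ by (\ref{comm}) and the Cauchy--Schwarz inequality. Hence $\tau(XY)=\tau(YX)$.

\section{Auxiliary results}

We keep the notation of Section 2. For $X,Y\in\A$ with $Y\ge0$ we have
\begin{equation}\label{ideal}
\tau(X^*YX)=\tau(Y^{1/2}XX^*Y^{1/2})\le\|X\|^2\,\tau(Y).
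\end{equation}

The following lemma allows us to add up estimates which are known only on separate pieces of a set. No constant in it depends on the number of pieces.

\medskip\noindent{\bf Lemma 3} {\sl Let $V\subset U$ be a disjoint union of measurable sets $V_1,\dots,V_n$. Suppose that $X,Y\in\A$ satisfy
$$
\|g\|\le\|Xg\|+\|Yg\|\qquad\forall g\in L^2(V_i),\ \ i=1,\dots,n.
$$
Then
$$
\sqrt{|V|}\le\sqrt{\tau(p_VX^*Xp_V)}+\sqrt{\tau(p_VY^*Yp_V)}.
$$}

\noindent{\bf Proof}. For $0<\theta<1$ put $W:=\theta^{-1}X^*X+(1-\theta)^{-1}Y^*Y$. Since $(a+b)^2\le a^2/\theta+b^2/(1-\theta)$, the assumption gives $p_{V_i}\le p_{V_i}Wp_{V_i}$. Consequently,
$$
|V|=\sum_i\tau(p_{V_i})\le\sum_i\tau(p_{V_i}W)=\tau(p_VW)=\tau(p_VWp_V).
$$
Taking the infimum over $\theta$, we obtain the lemma.

\medskip\noindent{\bf Lemma 4} {\sl If $E(\L)$ is a frame or a Riesz sequence in $L^2(S)$, then it is one in $L^2(S+h)$ for every $h\in\R^d$, with the same bounds. In both cases it satisfies the upper frame inequality on every finite union of translates of $S$.}

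\medskip\noindent{\bf Proof}. A translation multiplies each $e_\l$ by a constant of modulus one, which gives the first statement. The upper Riesz inequality and the upper frame inequality are dual to each other, so they are equivalent. The former passes to a finite union of sets by adding up the integrals.

\section{Proofs of the theorems}

We begin with Theorem 3. Both $H$-boundaries increase with $H$, and for a countable $H$ they are the unions of the corresponding boundaries over the finite subsets of $H$. So we may assume that $H$ is finite. Fix $u\in\R^d$ and put
$$
U:=(S+u)\cup\bigcup_{h\in H}(S+h),\qquad I:=\partial^-_HS,\qquad O:=\partial^+_HS.
$$
By Lemma 4, the results of Sections 2 and 3 apply to $U$.

\medskip\noindent{\bf Lemma 5} {\sl If $E(\L)$ is a Riesz sequence in $L^2(S)$, then statement (i) of Theorem 3 holds.}

\medskip\noindent{\bf Proof}. Take $D=D^+(\L)$. The Gram matrix $G:=Tp_ST^*$ satisfies $Aq\le G\le Bq$. Let $G^{-1}\in q\A q$ be its inverse on $\ell^2(\L)$, and set
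$$
F:=T^*G^{-1}Tp_S,\qquad P:=p_SF,\qquad P':=p_S-P.
$$
Here $P$ is the orthogonal projection onto the closed span of $E(\L)$ in $L^2(S)$. The function $Fg$ is the sum, on all of $U$, of the exponential series which represents $Pg$ on $S$. By Lemma 2, $\tau(P)=\tau(G^{-1}G)=D$, so that
\begin{equation}\label{def1}
\tau(P')=|S|-D.
\end{equation}
In particular, $D\le|S|$.

Split $I$ into finitely many disjoint sets $V_i$ such that $V_i\subset S\setminus(S+h_i)$ for some $h_i\in H$. Take $g\in L^2(V_i)$ with $\|g\|=1$, and write
$$
a:=\|P'g\|^2,\qquad b:=\|p_OFg\|^2,\qquad c:=G^{-1}Tg .
$$
Then $Fg=\sum c_\l e_\l$ on $U$. Using the upper Riesz inequality on $S$ and the lower one on $S+h_i$, we get
$$
1-a=\|Pg\|^2\le B\|c\|^2\le K\int_{S+h_i}|Fg|^2 .
$$
Now $S+h_i\subset(S\setminus V_i)\cup O$. On $S\setminus V_i$ we have $g=0$, and so $Fg=-P'g$ there. Also, $\|p_{V_i}P'g\|\ge\langle P'g,g\rangle=a$. Hence the last integral is at most $a-a^2+b$, which gives
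$$
(1-a)(1-Ka)\le Kb .
$$
If $Ka<1$, then the left side is at least $(1-Ka)^2\ge(1-\sqrt{Ka})^2$, because $K\ge1$. Thus $1\le\sqrt{Ka}+\sqrt{Kb}$. This inequality is trivial if $Ka\ge1$. We have shown that
$$
\|g\|\le\sqrt K\,\|P'g\|+\sqrt K\,\|p_OFg\|\qquad\forall g\in L^2(V_i).
$$
From Lemma 3 and (\ref{ideal}) it follows that
\begin{equation}\label{sum1}
\sqrt{|I|/K}\le\sqrt{\tau(P')}+\sqrt{\tau(F^*p_OF)}.
\end{equation}

To estimate the last term, note that $FF^*=T^*G^{-1}T\le A^{-1}T^*T$. By (\ref{values}),
$$
\tau(F^*p_OF)=\tau(p_OFF^*p_O)\le\frac{\tau(Tp_OT^*)}{A}=\frac{D|O|}{A}\le K|O|,
$$
since $D\le|S|=\|e_\l\|^2_{L^2(S)}\le B$. Together with (\ref{def1}) and (\ref{sum1}), this proves the lemma.

\medskip\noindent{\bf Lemma 6} {\sl If $E(\L)$ is a frame in $L^2(S)$, then statement (ii) of Theorem 3 holds.}

\medskip\noindent{\bf Proof}. Take $D=D^-(\L)$ and put $T_S:=Tp_S$. The frame operator $M:=T_S^*T_S$ satisfies $Ap_S\le M\le Bp_S$. Let $M^{-1}\in p_S\A p_S$ be its inverse on $L^2(S)$. Then
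$$
\Pi:=q-T_SM^{-1}T_S^*
$$
is the orthogonal projection onto the orthogonal complement of $T(L^2(S))$ in $\ell^2(\L)$. By Lemma 2,
\begin{equation}\label{def2}
\tau(\Pi)=D-|S|.
\end{equation}
In particular, $D\ge|S|$.

Set $V:=O\cap(S+u)$ and $R:=M^{-1}T_S^*Tp_V$. Since $V$ lies in a translate of $S$, we have $\|Tp_V\|^2\le B$. Also, $\|M^{-1}T_S^*\|^2=\|M^{-1}\|\le1/A$. Hence $\|R\|^2\le K$.

Split $V$ into finitely many disjoint sets $V_i$ such that $V_i\subset(S+h_i)\setminus S$ for some $h_i\in H$. Take $g\in L^2(V_i)$. The function $Rg$ belongs to $L^2(S)$, and
$$
T(g-Rg)=\Pi Tg .
$$
Write $Rg=f_1+f_2$, where $f_1$ is supported by $S\cap(S+h_i)$ and $f_2$ is supported by $S\setminus(S+h_i)\subset I$. The functions $g$ and $f_1$ have disjoint supports, both contained in $S+h_i$. Using the lower frame inequality on $S+h_i$ and the upper one on $S$, we get
$$
\sqrt A\,\|g\|\le\|T(g-f_1)\|\le\|\Pi Tg\|+\|Tf_2\|\le\|\Pi Tg\|+\sqrt B\,\|p_IRg\| .
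$$
Lemma 3 and (\ref{ideal}) now yield
\begin{align*}
\sqrt{A|V|}&\le\sqrt{\tau(p_VT^*\Pi Tp_V)}+\sqrt{B\,\tau(R^*p_IR)}\\
&\le\sqrt{B\,\tau(\Pi)}+\sqrt{BK|I|}.
\end{align*}
Dividing by $\sqrt B$ and using (\ref{def2}), we obtain the lemma.

\medskip\noindent{\bf Proof of Theorem 3}. Statements (i) and (ii) are Lemmas 5 and 6. For a Riesz basis both lemmas apply, so $|S|\le D^-(\L)\le D^+(\L)\le|S|$. The density terms in (i) and (ii) vanish, and (iii) follows.

\medskip\noindent{\bf Proof of Theorem 2}. For $\eta>0$, let $H=H_\eta$ be the set of rational points in the open ball $\{|h|<\eta\}$.

(i) Let $S$ be compact and $x\in\partial S$. Then $x\in S$. The set $\{h:x-h\notin S\}$ is open and has points arbitrarily close to the origin, so it meets $H$. Hence $\partial S\subset\partial^-_HS$. On the other hand,
$$
\partial^+_HS\subset\{x:0<\dist(x,S)<\eta\}.
$$
The sets on the right are bounded and decrease to the empty set as $\eta\to0$, so their measure tends to zero. Theorem 3 (i) gives $|\partial S|/K\le|S|-D^+(\L)$.

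(ii) Let $S$ be open and $x\in\partial S$. Then $x\notin S$, and the open set $\{h:x-h\in S\}$ meets $H$. Hence $\partial S\subset\partial^+_HS$. Further,
$$
\partial^-_HS\subset\{x\in S:\dist(x,\R^d\setminus S)<\eta\}.
$$
The sets on the right have finite measure and decrease to the empty set as $\eta\to0$. The result follows from Theorem 3 (ii).

\medskip\noindent{\bf Proof of Theorem 1}. As we have seen, a Riesz basis satisfies $D^+(\L)=D^-(\L)=|S|$. If $S$ is compact, then $|\partial S|=0$ by Theorem 2 (i). If $S$ is open, then Theorem 2 (ii) shows that $|\partial S\cap(S+u)|=0$ for every $u$. Integrating over $u$, we get $|\partial S|\,|S|=0$. This completes the proof.

\medskip
It remains to verify the sharpness claimed in Remark 2.

For (ii), let $C\subset[0,1/4]$ be a Cantor set of positive measure, and let $S=(0,1)\setminus C$. The system $E(\Z)$ is a frame in $L^2(S)$ with $K=1$. Since $C\subset S-1/2$, the supremum in (ii) is equal to $|C|$, and both sides of (ii) are equal to $1$.

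For (i), we use the following result, which is Lemma 9 of [NOU] after re-scaling.

\medskip\noindent{\bf Theorem A} {\sl There are absolute constants $c_0,C_0>0$ such that for every set $V\subset[0,1]$ of positive measure there is a set $\Gamma\subset\Z$ for which $E(\Gamma)$ is a frame in $L^2(V)$ with bounds $c_0|V|$ and $C_0|V|$.}

\medskip
Let $S\subset[0,1]$ be a compact nowhere dense set of measure $1-\epsilon$, where $0<\epsilon<\min(1/2,1/C_0)$. Apply Theorem A to $V=[0,1]\setminus S$, and put $\L:=\Z\setminus\Gamma$. By (\ref{values}) and (\ref{ideal}), applied to $\Gamma$ and $U=V$, the density $D^+(\Gamma)$ does not exceed the upper frame bound $C_0\epsilon$. Hence $D^+(\L)\ge1-C_0\epsilon$.

By Parseval's equality, $E(\L)$ satisfies the upper frame inequality in $L^2(V)$ with the constant $1-c_0\epsilon$. By duality, the upper Riesz inequality holds on $V$ with the same constant. Since $E(\L)$ is orthonormal on $[0,1]$, it is a Riesz sequence in $L^2(S)$ with bounds $A=c_0\epsilon$ and $B=1$. As $|\partial S|=|S|\ge1/2$, we conclude that
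$$
|S|-D^+(\L)\le C_0\epsilon\le\frac{2C_0}{c_0}\cdot\frac{|\partial S|}{K}.
$$
So the correction term in Theorem 2 (i) has the right order for arbitrarily large $K$.

\section{References}

\noindent [Be] E. B\'edos. On F\o lner nets, Szeg\H{o}'s theorem and other eigenvalue distribution theorems. Expo. Math. 15 (1997), 193--228.

\medskip\noindent [BV1] M. Bownik, J. T. van Velthoven. On exponential frames near the critical density. arXiv:2411.19562.

\medskip\noindent [BV2] M. Bownik, J. T. van Velthoven. Riesz sequences near the critical density. arXiv:2609.21589.

\medskip\noindent [DL] A. Debernardi, N. Lev. Riesz bases of exponentials for convex polytopes with symmetric faces. J. Eur. Math. Soc. 24 (2022), 3017--3029.

\medskip\noindent [GL] S. Grepstad, N. Lev. Multi-tiling and Riesz bases. Adv. Math. 252 (2014), 1--6.

\medskip\noindent [KLM] M. N. Kolountzakis, N. Lev, M. Matolcsi. Spectral sets and weak tiling. Sampl. Theory Signal Process. Data Anal. 21 (2023).

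\medskip\noindent [KN] G. Kozma, S. Nitzan. Combining Riesz bases. Invent. Math. 199 (2015), 267--285.

\medskip\noindent [KNO] G. Kozma, S. Nitzan, A. Olevskii. A set with no Riesz basis of exponentials. Rev. Mat. Iberoam. 39 (2023). arXiv:2110.02090.

\medskip\noindent [L] H. J. Landau. Necessary density conditions for sampling and interpolation of certain entire functions. Acta Math. 117 (1967), 37--52.

\medskip\noindent [Le] D. G. Lee. Countable unions of intervals without Riesz spectra. arXiv:2610.40400.

\medskip\noindent [NO] S. Nitzan, A. Olevskii. Revisiting Landau's density theorems for Paley--Wiener spaces. C. R. Math. 350 (2012), 509--512.

\medskip\noindent [NOU] S. Nitzan, A. Olevskii, A. Ulanovskii. Exponential frames on unbounded sets. Proc. Amer. Math. Soc. 144 (2016), 109--118.

\medskip\noindent [OC] J. Ortega-Cerd\`a. There are no Riesz bases of exponentials in balls and triangles. arXiv:2609.18426.

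\medskip\noindent [W] Z. Wan. Sets with no Riesz bases of exponentials. arXiv:2609.16674.

\end{document}
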